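\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Free transmission problems in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two-phase free boundary problems in which the phases obey two different elliptic equations and the balance law across the interface is isotropic at large slopes, as in $|\nabla u^+|^2-|\nabla u^-|^2=1$. We prove that viscosity solutions in $\R^3$ are locally Lipschitz, however large the jump between the operators. The theorem covers any two linear operators with continuous coefficients, as well as concave--convex pairs of fully nonlinear operators. Such an estimate was known in the plane, and it fails in dimension four. The method also gives interior $C^{1,\beta}$ estimates for three-dimensional nondivergence equations made of two materials, distributed in an arbitrary measurable way.
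\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A transmission problem couples two diffusion processes across a surface. When the surface is given in advance, as for an inclusion in a composite material, gradient bounds are derived from its smoothness \cite{LV,LN}. The situation changes when the surface is a level set of the unknown. Think of a block of ice in a warm fluid. The temperature obeys one equation where it is negative and another where it is positive, a balance law ties the two slopes along the melting surface, and nothing is known beforehand about that surface. A model for such a situation is
\begin{equation}\label{model}
\begin{cases}
\tr(A_+(x)D^2u)=f_+ & \text{in }\{u>0\},\\
\tr(A_-(x)D^2u)=f_- & \text{in }\{u<0\},\\
|\nabla u^+|^2-|\nabla u^-|^2=Q(x) & \text{on the interface}.
\end{cases}
\end{equation}
The first question about \eqref{model} is whether $\nabla u$ is bounded. This is the best regularity one can expect, and it is the starting point for the blow-up analysis of the interface.

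\medskip

When both operators are the Laplacian, the answer is given by the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}. De Silva and Savin \cite{DS} obtained the Lipschitz estimate for a single fully nonlinear operator, without a monotonicity formula, for balance laws that are linear and isotropic at large slopes. For two operators the formula survives when the matrices are proportional \cite{KLS}, but in general it holds only with a worse exponent \cite{ST}. Amaral and Teixeira \cite{AT} studied minimizers of an energy with two different media. They proved H\"older estimates, with an exponent that tends to one as the jump between continuous media tends to zero. Caffarelli, De Silva and Savin \cite{CDS} then proved the Lipschitz estimate \emph{in the plane}, for any two linear operators and very general laws, by a topological argument. They also observed that in $\R^3$ it fails for a suitably designed law. Flat and Lipschitz free boundaries for two operators have long been understood \cite{F,FS}. To our knowledge, however, the Lipschitz estimate for \eqref{model} with an arbitrary pair $A_\pm$ has remained open in the physical dimension; see the survey \cite{FLS}.

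\medskip

The purpose of this paper is to prove that estimate. We first describe the set-up. Fix $0<\lambda\le\Lambda$, let $\A$ be the set of symmetric matrices with eigenvalues in $[\lambda,\Lambda]$, and put
$$
\M^+(X)=\max_{A\in\A}\tr(AX),\qquad \M^-(X)=\min_{A\in\A}\tr(AX).
$$
An operator $F$ is called \emph{elliptic} if $F(0)=0$ and $\M^-(X-Y)\le F(X)-F(Y)\le\M^+(X-Y)$. In $B_1\subset\R^n$, $n\ge2$, we consider continuous solutions of
\begin{equation}\label{P}\tag{P}
\begin{cases}
F_+(D^2u,x)=f_+ & \text{in }\{u>0\},\\
F_-(D^2u,x)=f_- & \text{in }\{u<0\},\\
u_\nu^+=G(u_\nu^-,\nu,x) & \text{on }\{u=0\}.
\end{cases}
\end{equation}
Here $u^\pm=\max\{\pm u,0\}$, $\nu$ is the normal pointing to the positive phase, and $u_\nu^\pm$ are the two slopes. The sources $f_\pm$ are bounded and continuous in their phases, and $\|f\|_\infty$ is the larger of their sup norms. We record the law through the ratio of the slopes,
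$$
g(p,x):=\frac{G(|p|,p/|p|,x)}{|p|}.
$$
Given a modulus of continuity $\omega$ and constants $K\ge1$ and $\sigma\in(0,1)$, we make the following assumptions.

\begin{itemize}
\item[(H1)] $F_\pm(\cdot,x)$ are elliptic, and $|F_\pm(X,x)-F_\pm(X,y)|\le\omega(|x-y|)\|X\|$.
\item[(H2)] For each $x$ there are $A_\pm\in\A$ such that, for all $X$,
$$F_+(X,x)\le\tr(A_+X),\qquad F_-(X,x)\ge\tr(A_-X).$$
\item[(H3)] The quadratic forms of these two matrices are proportional on some hyperplane of $\R^n$.
\item[(H4)] There is a function $\kappa(x)\in[1/K,K]$ such that, for $|p|>K$, the ratio $g$ is $C^1$ in $p$ and
\begin{gather*}
|g(p,x)-\kappa(x)|+|p|\,|\nabla_pg(p,x)|\le\omega(1/|p|),\\
|g(p,x)-g(p,y)|\le K|x-y|^\sigma .
\end{gather*}
\end{itemize}

Condition (H2) holds for any two linear operators. It also holds whenever $F_+$ is concave and $F_-$ is convex, by taking supporting planes at $X=0$. Condition (H3) is \emph{automatically satisfied when $n\le3$}, see Lemma \ref{sections}. In higher dimensions it holds, for instance, if $A_+-\mu A_-$ has rank one for some $\mu>0$. Condition (H4) holds for every $C^1$ law $G=G(t)$ with $G'(t)\to\kappa\in(0,\infty)$ as $t\to\infty$. It also holds for the law in \eqref{model} if $Q$ is bounded and H\"older continuous.

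\medskip

All equations are understood in the viscosity sense. To formulate the free boundary condition, write
$$
u_a:=\frac{u^+}{a}-u^-\qquad(a>0).
$$
We require the following: \emph{if $\varphi\in C^2$ touches $u_a$ from below (resp.\ above) at a zero $x_0$ of $u$, and $p=\nabla\varphi(x_0)$ satisfies $|p|>K$, then $a\le g(p,x_0)$ (resp.\ $a\ge g(p,x_0)$).} This is the condition of \cite{CDS,DS}, imposed only at large slopes. In those papers the second equation is assumed in the interior of $\{u\le0\}$, and the free boundary condition only on $\partial\{u>0\}$. Such functions are solutions in our sense, since Hopf's lemma rules out the above contacts in the interior of $\{u\le0\}$. A constant is called \emph{universal} if it depends only on $n,\lambda,\Lambda,\omega,K$ and $\sigma$.

\medskip

Our main result, Theorem \ref{main}, states that under (H1)--(H4) every bounded solution of \eqref{P} satisfies
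\begin{equation}\label{lip}
\|\nabla u\|_{L^\infty(B_{1/2})}\le C\big(1+\|u\|_{L^\infty(B_1)}+\|f\|_\infty\big)
\end{equation}
with $C$ universal. In particular, \emph{solutions of \eqref{model} in $\R^3$ are Lipschitz for every pair of continuous, uniformly elliptic matrices $A_\pm$}. No closeness between the media is assumed.

\medskip

Sections \ref{sec:holder} and \ref{sec:flat} contain the compactness and flatness results that reduce \eqref{lip} to a Liouville theorem. This part follows the schemes of \cite{DS} and \cite{D,DFS1}, and we include proofs in the generality we need. At large slopes the balance law only says that the gradient has no jump. With one operator the limiting problem is then a translation invariant equation, and the known $C^{1,\alpha}$ theory applies. With two operators it is an equation whose coefficients jump across an unknown set, and a priori it offers nothing beyond the Krylov--Safonov estimate.

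\medskip

The new idea appears in Section \ref{sec:lift}. Any two concentric ellipsoids in $\R^3$ have a pair of homothetic central sections. In suitable coordinates this means that the two linear operators agree, up to a factor, on functions independent of $x_3$. We show that, as a consequence, the positive part of
$$
W(x_1,x_2,s,t)=u(x_1,x_2,s)-u(x_1,x_2,t)
$$
is a subsolution of a \emph{uniformly} elliptic equation in $\R^4$, regardless of the shape of the interface. Since $W$ vanishes on the hyperplane $\{s=t\}$, interior bounds for $\partial_3u$ become boundary estimates on a half-space. This leads in Section \ref{sec:global} to the classification of global solutions with linear growth, Theorem \ref{liouville}, and in Section \ref{sec:lip} to \eqref{lip}.

\medskip

Section \ref{sec:diff} gives two further applications. If the law is $u_\nu^+=u_\nu^-$, solutions are $C^{1,\beta}$, Theorem \ref{diff}. This is the nondivergence free transmission problem of \cite{PSw,PS}, where regularity was obtained for two operators close to a common convex one. Moreover, if a coefficient matrix in $\R^3$ equals $A_+$ on an \emph{arbitrary measurable set} and $A_-$ on its complement, then solutions of the nondivergence equation are $C^{1,\beta}$, Theorem \ref{composite}. This extends Nirenberg's planar estimate \cite{N} to three-dimensional composites of two materials. For general measurable coefficients in $\R^3$ there is no Lipschitz estimate \cite{Sa}, and not even a $W^{1,1}$ estimate \cite{LST}. In Section \ref{sec:four} an elementary example shows that all these results fail in dimension four without (H3).

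\medskip

One limitation should be stated. The Euler--Lagrange condition for the energy in \cite{AT} prescribes $\langle A_+\nabla u^+,\nabla u^+\rangle-\langle A_-\nabla u^-,\nabla u^-\rangle$. Unless $A_+$ and $A_-$ are proportional, this law depends on $\nu$ at leading order and violates (H4). The same is true of the balance of conormal fluxes. We do not decide whether \eqref{lip} holds in $\R^3$ for these two laws. By the example in \cite{CDS}, some restriction on the law is unavoidable.

\section{Universal H\"older estimates}\label{sec:holder}

In this section we identify the problem satisfied by blow-ups at large slope. We write $w\in\cS$ if $w$ is continuous and $\M^-(D^2w)\le0\le\M^+(D^2w)$. We shall use the following known facts. The constants $\gamma_0,c_0\in(0,1)$ and $C$ depend only on dimension and ellipticity, unless stated otherwise.

\medskip

\noindent(T1) \emph{Interior estimates} \cite[Chapters 4, 5 and 8]{CC}. If $\M^-(D^2w)\le f_0$ and $\M^+(D^2w)\ge-f_0$ in $B_1$ for a constant $f_0\ge0$, then $\|w\|_{C^{\gamma_0}(B_{1/2})}\le C(\|w\|_\infty+f_0)$. If $F(D^2w,x)=f$, with $F$ as in (H1), $f$ continuous and $|f|\le f_0$, the same bound holds for the $C^{1,\gamma_0}$ norm, with $C$ depending also on $\omega$. In particular, entire solutions of $F(D^2w)=0$ with at most linear growth are affine.

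\medskip

\noindent(T2) \emph{Growth lemma}, a rescaled consequence of the $L^\eps$ estimate of \cite{IS2}. Let $w\ge0$ be lower semicontinuous in $B_{2r}$ and let $\ell>0$. Suppose that $\M^-(D^2\varphi)\le c_0\ell/r^2$ at every point where a test function $\varphi$ touches $w$ from below with $|\nabla\varphi|\ge c_0\ell/r$. If $w\ge\ell$ on at least half of $B_r$, then $w\ge c_0\ell$ in $B_r$.

\medskip

\noindent(T3) \emph{Estimates on a half-space.} Let $H$ be an open half-space with $0\in\partial H$, and let $d=\dist(\cdot,\partial H)$. The functions below are continuous up to $\partial H$.
\begin{itemize}
\item[(a)] If $\M^+(D^2w)\ge0$ and $w\le1$ in $H\cap B_1$, and $w=0$ on $\partial H$, then $w\le Cd$ in $H\cap B_{1/2}$.
\item[(b)] If $\M^-(D^2w)\le0$ and $w\ge0$ in $H$, and $w\ge1$ on a ball $B\Subset H$, then $w\ge cd$ in $H\cap B_1$, where $c>0$ depends also on $B$.
\item[(c)] If $w\in\cS$ in $H\cap B_1$ and $\|w\|_\infty+\|w\|_{C^{1,\gamma_0}(\partial H\cap B_1)}\le1$, then there is $q$ with $|q|\le C$ and $|w(x)-w(0)-q\cdot x|\le C|x|^{1+\gamma_0}$ in $H\cap B_1$.
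\end{itemize}
Items (a) and (b) follow from the usual radial barriers. Item (c) is Krylov's boundary estimate \cite{K}, in the form of \cite[Theorem 1.1]{SS}.

\medskip

\noindent(T4) \emph{Theorem on sums} \cite[Theorem 3.2]{CIL}. Let $v_1,v_2$ be continuous and $\Psi\in C^2$. Suppose that $v_1(x)-v_2(y)-\Psi(x,y)$ has a local maximum at $(x,y)$. Then for each $\tau>0$ there are matrices $X$ and $Y$, from the closed superjet of $v_1$ at $x$ and the closed subjet of $v_2$ at $y$, such that $\diag(X,-Y)\le D^2\Psi(x,y)+\tau I$.

\medskip

We also recall that supersolutions have no convex corners. If $\varphi(x_0)=0$, $\nabla\varphi(x_0)\ne0$ and $a>b$, then for every $N$
\begin{equation}\label{corner}
a\varphi^+-b\varphi^-\ge\frac{a+b}{2}\,\varphi+N\varphi^2\qquad\text{near }x_0.
\end{equation}
Letting $N\to\infty$, we see that the left-hand side cannot touch from below, at $x_0$, a function with $\M^-(D^2u)\le C$. The symmetric statement holds for subsolutions and concave corners.

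\medskip

It is convenient to normalize the data. For $0\le\delta\le1/4$, we call $u$ a \emph{$\delta$-solution in $B_R$} if it solves \eqref{P} in $B_R$ with elliptic operators, the free boundary condition holds for all $|p|>\delta$, and
\begin{equation}\label{delta}
\begin{gathered}
|F_\pm(X,x)-F_\pm(X,0)|\le\delta\|X\|,\qquad |f_\pm|\le\delta,\\
|g(p,x)-1|+|p|\,|\nabla_pg(p,x)|\le\delta,\qquad |g(p,x)-g(p,0)|\le\delta|x|^\sigma
\end{gathered}
\end{equation}
for $x\in B_R$ and $|p|>\delta$. Thus a $0$-solution has operators independent of $x$, no sources, and $g\equiv1$.

Such solutions arise by scaling. Let $u$ solve \eqref{P} under (H1)--(H4), let $\kappa_0=\kappa(x_0)$, and set
\begin{equation}\label{scaling}
v(x)=\frac{u_{\kappa_0}(x_0+rx)}{Mr}.
\end{equation}
Then $v$ solves \eqref{P} with the operators $t_\pm^{-1}F_\pm(t_\pm X,x_0+rx)$, where $t_+=\kappa_0M/r$ and $t_-=M/r$. These operators still satisfy (H2) and (H3). The new sources are bounded by $Kr\|f\|_\infty/M$, and the new ratio is $g(Mp,x_0+rx)/\kappa_0$ for $|p|>K/M$. Using (H4) on the set $|p|>M^{-1/2}$, we find that for each fixed $R$
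\begin{equation}\label{small}
\begin{gathered}
v\text{ is a $\delta$-solution in }B_R,\text{ where }\delta\to0\\
\text{as }r\to0,\quad M\to\infty,\quad r\|f\|_\infty/M\to0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{holder}
Uniformly bounded families of $\frac14$-solutions are locally uniformly H\"older continuous.
\end{lemma}

\begin{proof}
Since $\frac34\le g\le\frac54$, no test function with $|\nabla\varphi|\ge1$ can touch $u_2$ from below, or $u_{1/2}$ from above, at a zero of $u$. Hence $\M^-(D^2u_2)\le1$ and $\M^+(D^2u_{1/2})\ge-1$ for all test functions with $|\nabla\varphi|\ge1$.

Let $m$ and $m+4\ell$ be the infimum and the supremum of $u$ in a ball $B_{2r}$ with $r\le1$, and suppose that $c_0\ell\ge r$. If $u\ge m+2\ell$ on half of $B_r$, we apply (T2) to $u_2-\inf u_2$, which lies between $\frac12(u-m)$ and $u-m$. Otherwise we apply it to $\sup u_{1/2}-u_{1/2}$. Altogether,
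$$
\osc_{B_r}u\le\max\Big\{\Big(1-\frac{c_0}{8}\Big)\osc_{B_{2r}}u,\ \frac{4r}{c_0}\Big\},
$$
and the lemma follows by iteration.
\end{proof}

\begin{lemma}[Compactness]\label{compact}
Let $u_k$ be uniformly bounded $\delta_k$-solutions in $B_R$, with operators $F^k_\pm$ and $\delta_k\to0$. Along a subsequence, $F^k_\pm\to F_\pm$ and $u_k\to u$ locally uniformly. The limit $u$ is a $0$-solution for $F_\pm$, and
\begin{equation}\label{minmax}
\min\{F_+(D^2u),F_-(D^2u)\}\le0\le\max\{F_+(D^2u),F_-(D^2u)\}\quad\text{in }B_R .
\end{equation}
If $F^k_\pm(\cdot,0)$ satisfy {\rm(H2)} and {\rm(H3)}, so do $F_\pm$.
\end{lemma}

\begin{proof}
We may assume that $\delta_k>0$. Convergence follows from Lemma \ref{holder} and the Arzel\`a--Ascoli theorem. The equations in $\{\pm u>0\}$ and the conditions (H2), (H3) pass to the limit. We prove the first inequality in \eqref{minmax}; the second is symmetric. Put $F=\min\{F_+,F_-\}$, and let $\varphi$ touch $u$ strictly from below at $x_0$.

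Suppose first that $\nabla\varphi(x_0)\ne0$. With $a_k=1+2\delta_k$, the functions $(u_k)_{a_k}-\varphi$ have local minima at points $x_k\to x_0$. Since $a_k>g_k$, the free boundary condition shows that $u_k(x_k)\ne0$ for large $k$. So one of the two equations holds at $x_k$, and in the limit $F(D^2\varphi(x_0))\le0$.

If $\nabla\varphi(x_0)=0$, we argue as in \cite{IS1}. We may take $x_0=0$ and $\varphi=u(0)+\frac12Xx\cdot x$. Suppose that $F(X)>0$. Then $X$ has a unit eigenvector $e$ with positive eigenvalue. For small $\eta>0$, the function $u-\varphi-\eta|e\cdot x|$ has a local minimum at a point $x_\eta$ near $0$. Changing the sign of $e$, we may assume $e\cdot x_\eta\ge0$. Then $u-\varphi-\eta\,e\cdot x$ also has a local minimum at $x_\eta$, and $e\cdot(Xx_\eta+\eta e)>0$. The previous case gives $F(X)\le0$, a contradiction.

Finally, \eqref{minmax} implies $u\in\cS$. By \eqref{corner}, $u$ satisfies the free boundary condition with $g\equiv1$.
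\end{proof}

Applying the lemma to a constant sequence, we see that every $0$-solution satisfies \eqref{minmax}.

\section{Flat solutions}\label{sec:flat}

We now show that a $\delta$-solution which is close to a nonzero linear function stays under control at all smaller scales. Conditions (H2) and (H3) play no role here. We begin with the linearized problem, for which the result is due to De Silva, Ferrari and Salsa \cite{DFS1,DFS2}.

\begin{lemma}\label{flatinterface}
Let $F_\pm$ be elliptic operators independent of $x$. Let $v\in\cS$ in $B_1$ satisfy $|v|\le1$ and $F_\pm(D^2v)=0$ in $B_1\cap\{\pm x_n>0\}$. Then there is $q\in\R^n$ such that
$$
|q|\le C_1,\qquad |v(x)-v(0)-q\cdot x|\le C_1|x|^{1+\gamma_0}\quad\text{in }B_{1/2},
$$
with $C_1$ universal.
\end{lemma}

\begin{proof}
We first show that the difference of two such functions $v_1,v_2$ belongs to $\cS$. By symmetry it suffices to prove $\M^+(D^2(v_1-v_2))\ge0$. Suppose that $\varphi$ touches $v_1-v_2$ strictly from above at the center of a small closed ball $B$, and that $\M^+(D^2\varphi)\le-\theta<0$ in $B$. Write $x=(x',x_n)$ and maximize over $B\times B$ the function
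$$
v_1(x)-v_2(y)-\varphi(x)+\eta\sqrt{r^2+x_n^2}-\frac{|x'-y'|^2}{2\eps}-\frac{(x_n-y_n)^2}{2\eps'} .
$$
Fix $\eta$ and $\eps$ so small that the maximum points $(x,y)$ are interior for all $r\le1$ and $\eps'\le\eps$. Given $r$, take $\eps'$ so small that $|x_n-y_n|<r$ at these points. By (T4), for all $\zeta,\bar\zeta\in\R^n$ with $\zeta_n=\bar\zeta_n$,
\begin{equation}\label{sums}
X\zeta\cdot\zeta-Y\bar\zeta\cdot\bar\zeta\le D^2\varphi(x)\zeta\cdot\zeta-\eta h\zeta_n^2+\frac{|\zeta-\bar\zeta|^2}{\eps}+\tau\big(|\zeta|^2+|\bar\zeta|^2\big),
\end{equation}
where $h=r^2(r^2+x_n^2)^{-3/2}$ and $\tau\in(0,1)$ is arbitrary.

If $|x_n|\ge r$, then $x$ and $y$ lie in the same open half-space, so $\M^+(X-Y)\ge0$. Taking $\zeta=\bar\zeta$ in \eqref{sums} gives $0\le-\theta+2n\Lambda\tau$, which is false for small $\tau$.

If $|x_n|<r$, then $h\ge1/(3r)$. Since $v_1,v_2\in\cS$, there are positive multiples $P,Q$ of matrices in $\A$ with $P_{nn}=Q_{nn}=1$ and $\tr(PX)\ge0\ge\tr(QY)$. Let $b=Pe_n$ and $c=Qe_n$. The matrices $P-b\otimes b$ and $Q-c\otimes c$ are nonnegative and annihilate $e_n$. Hence they equal $\sum_{i<n}\xi_i\otimes\xi_i$ and $\sum_{i<n}\bar\xi_i\otimes\bar\xi_i$, for universally bounded vectors orthogonal to $e_n$. Adding \eqref{sums} over the pairs $(b,c)$, $(\xi_i,0)$ and $(0,\bar\xi_i)$, we get
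$$
0\le C\big(\|D^2\varphi\|_{L^\infty(B)}+\eps^{-1}+1\big)-\frac{\eta}{3r},
$$
which is false for small $r$. Thus $v_1-v_2\in\cS$.

In particular, all difference quotients of $v$ in directions $e\perp e_n$ belong to $\cS$. The iteration of (T1) in \cite[Lemma 5.6 and Corollary 5.7]{CC} then gives a local $C^{\gamma_0}$ bound for $\partial_ev$. So the trace of $v$ on $\{x_n=0\}$ is $C^{1,\gamma_0}$, and (T3)(c) gives the desired expansion in each half-ball, with vectors $q^\pm$. The blow-up of $v-v(0)$ at the origin belongs to $\cS$ and equals $q^\pm\cdot x$ in $\{\pm x_n\ge0\}$. By \eqref{corner}, $q^+=q^-$.
\end{proof}

Fix $\gamma=\min\{\gamma_0/2,\sigma\}$ and a universal $\rho\in(0,1/2)$ with $C_1\rho^{1+\gamma_0}\le\frac12\rho^{1+\gamma}$. We abbreviate $g(p)=g(p,0)$.

\begin{lemma}[Improvement of flatness]\label{improve}
There is a universal $\eps_0\in(0,1/4]$ with the following property. Let $u$ be an $\eps_0$-solution in $B_1$ with $u(0)=0$, let $0<\eps\le\eps_0$, and let $\frac12\le|p|\le2$. Suppose that
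$$
|f_\pm|\le\eps_0\eps,\qquad |g(q,x)-g(q)|\le\eps_0\eps\ \text{ for }|q|>\eps_0,\qquad |u_{g(p)}-p\cdot x|\le\eps
$$
in $B_1$. Then there is $\bar p$ with $|\bar p-p|\le C_1\eps$ such that
$$
|u_{g(\bar p)}-\bar p\cdot x|\le\rho^{1+\gamma}\eps\quad\text{in }B_\rho .
$$
\end{lemma}

\begin{proof}
Suppose that the statement fails for $\eps_0=\delta_k\to0$, with data $u_k$, $F^k_\pm$, $g_k$, $\eps_k\le\delta_k$ and $p_k\to p$. Put $a_k=g_k(p_k)\to1$ and
$$
v_k=\frac{(u_k)_{a_k}-p_k\cdot x}{\eps_k},\qquad\text{so that}\quad |v_k|\le1,\quad v_k(0)=0 .
$$
On compact subsets of $B_1\cap\{\pm p\cdot x>0\}$ we have $\pm u_k>0$ for large $k$. There $v_k$ solves an equation with right-hand side $O(\delta_k)$ and operator $t^{-1}F^k_\pm(tX,x)$, where $t=a_k\eps_k$ or $t=\eps_k$. Along a subsequence these operators converge to elliptic operators $F_\pm$ independent of $x$. By (T1), we may also assume that $v_k$ converges locally uniformly off the hyperplane $\{p\cdot x=0\}$, to a solution of the limiting equations.

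Let $\underline v\le\overline v$ be the lower and upper half-relaxed limits of $v_k$. We claim that $\M^-(D^2\underline v)\le0$ in $B_1$. Let $\varphi$ touch $\underline v$ strictly from below at $x_0$, and set $b_k=a_k+\sqrt{\delta_k}\,\eps_k$. Since
$$
w_k:=\frac{(u_k)_{b_k}-p_k\cdot x}{\eps_k}=v_k+O(\sqrt{\delta_k}),
$$
along a subsequence $w_k-\varphi$ has local minima at points $x_k\to x_0$. Thus $(u_k)_{b_k}$ is touched from below at $x_k$ by a function with gradient $q_k=p_k+O(\eps_k)$. By our hypotheses,
$$
g_k(q_k,x_k)\le a_k+O(\delta_k\eps_k)<b_k
$$
for large $k$. The free boundary condition therefore forces $u_k(x_k)\ne0$, and the equation at $x_k$ gives $\M^-(D^2\varphi(x_k))\le C\delta_k$. This proves the claim. In the same way, $\M^+(D^2\overline v)\ge0$.

Next we show that $\underline v=\overline v$. In a ball $B_{2r}(x)\subset B_1$, let $m=\inf\underline v$ and $m+2\ell=\sup\overline v$. Since $\underline v=\overline v$ almost everywhere, one of the supersolutions $\underline v-m$ and $m+2\ell-\overline v$ is at least $\ell$ on half of $B_r(x)$. By (T2), the quantity $\sup\overline v-\inf\underline v$ decreases by a fixed factor from $B_{2r}(x)$ to $B_r(x)$. Iterating, we get $\underline v(x)=\overline v(x)$.

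So $v_k$ converges locally uniformly in $B_1$ to some $v\in\cS$ with $v(0)=0$. Lemma \ref{flatinterface}, after a rotation, gives $q$ with $|q|\le C_1$ and $|v-q\cdot x|\le\frac12\rho^{1+\gamma}$ in $B_\rho$. Let $\bar p_k=p_k+\eps_kq$. Then $g_k(\bar p_k)=a_k+O(\delta_k\eps_k)$, and hence in $B_\rho$
$$
\big|(u_k)_{g_k(\bar p_k)}-\bar p_k\cdot x\big|\le\eps_k\big(|v_k-q\cdot x|+O(\delta_k)\big)\le\rho^{1+\gamma}\eps_k
$$
for large $k$. This is a contradiction.
\end{proof}

\begin{proposition}\label{flat}
There is a universal $\delta_0>0$ with the following property. Let $u$ be a $\delta_0$-solution in $B_1$ with $u(0)=0$ and $|u-e\cdot x|\le\delta_0$ for a unit vector $e$. Then there is $p$ with $\frac12\le|p|\le2$ such that
$$
|u_{g(p)}-p\cdot x|\le|x|^{1+\gamma}\quad\text{in }B_1 .
$$
In particular, $|u(x)|\le4|x|$ in $B_1$.
\end{proposition}

\begin{proof}
Let $\eps\le\eps_0$ be small and put $\delta_0=\eps_0\eps$, $p_0=e$. Then $|u_{g(e)}-e\cdot x|\le3\delta_0\le\eps$. We apply Lemma \ref{improve} successively to $\rho^{-j}u(\rho^jx)$, with $\eps\rho^{j\gamma}$ in place of $\eps$. This is allowed because the rescaled sources are bounded by $\delta_0\rho^j$, the oscillation of the ratio in $x$ is at most $\delta_0\rho^{j\sigma}$, and $\gamma\le\sigma$. We obtain vectors $p_j$ with
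$$
|p_{j+1}-p_j|\le C_1\eps\rho^{j\gamma},\qquad |u_{g(p_j)}-p_j\cdot x|\le\eps\rho^{j(1+\gamma)}\quad\text{in }B_{\rho^j}.
$$
If $\eps$ is universally small, all $p_j$ stay in $B_{1/2}(e)$, so the induction continues. Let $p=\lim p_j$. We have $|p-p_j|+|g(p)-g(p_j)|\le C\eps\rho^{j\gamma}$, and $|u|\le C\rho^j$ in $B_{\rho^j}$. Hence $|u_{g(p)}-p\cdot x|\le C\eps|x|^{1+\gamma}$, and it remains to take $C\eps\le1$.
\end{proof}

\section{Lifting to one more dimension}\label{sec:lift}

This section contains the key observation of the paper. We start with the place where the dimension enters. The next lemma is the classical existence of circular sections of an ellipsoid, familiar in elasticity from the theory of twinning \cite{BJ}.

\begin{lemma}\label{sections}
If $n\le3$, any two matrices $A_\pm\in\A$ satisfy {\rm(H3)}.
\end{lemma}

\begin{proof}
Let $\mu$ be the second largest eigenvalue of $A_-^{-1}A_+$, counted with multiplicity. Then $A_+-\mu A_-$ has at most one positive and at most one negative eigenvalue. Its quadratic form is thus $\ell_1^2-\ell_2^2$ for two linear forms, possibly zero, and it vanishes on $\{\ell_1=\ell_2\}$. This set contains a hyperplane.
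\end{proof}

Assume (H3), and rotate coordinates so that the hyperplane is $e_n^\perp$. Then, for some $\mu\in[\lambda/\Lambda,\Lambda/\lambda]$,
\begin{equation}\label{block}
A_+\text{ and }\mu A_-\text{ have the same upper left }(n-1)\times(n-1)\text{ block}.
\end{equation}
Two matrices with this property can be glued along their common block without loss of ellipticity.

\begin{lemma}\label{glue}
Let $P,Q$ be symmetric $n\times n$ matrices with eigenvalues in $[\theta,1/\theta]$ and with the same upper left $(n-1)\times(n-1)$ block. There is a symmetric $(n+1)\times(n+1)$ matrix $E$, with eigenvalues in $[\hat\theta,1/\hat\theta]$ for some $\hat\theta=\hat\theta(n,\theta)>0$, whose quadratic form satisfies
$$
E[\xi,s,0]=P[\xi,s],\qquad E[\xi,0,t]=Q[\xi,t]\qquad(\xi\in\R^{n-1},\ s,t\in\R).
$$
\end{lemma}

\begin{proof}
Let $P'$ be the common block. Completing squares,
$$
P[\xi,s]=P'[\xi+sb]+\beta_1s^2,\qquad Q[\xi,t]=P'[\xi+tc]+\beta_2t^2,
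$$
where $|b|,|c|\le\theta^{-2}$ and $\beta_1,\beta_2\in[\theta,1/\theta]$. Define
$$
E[\xi,s,t]=P'[\xi+sb+tc]+\beta_1s^2+\beta_2t^2 .
$$
The eigenvalue bounds follow because the map $(\xi,s,t)\mapsto(\xi+sb+tc,s,t)$ and its inverse have norms controlled by $\theta$.
\end{proof}

Fix $\theta=\theta(\lambda,\Lambda)$ such that all matrices in $\A$, and their multiples by $\mu\in[\lambda/\Lambda,\Lambda/\lambda]$, have eigenvalues in $[\theta,1/\theta]$. Let $\widehat\M^\pm$ be the Pucci operators in $\R^{n+1}$ with constants $\hat\theta$ and $1/\hat\theta$. The proof of the next result uses doubling of variables \cite{IL}. In probabilistic terms, we couple two diffusions so that they share their first $n-1$ coordinates, and we give their last coordinates independent additional noise; compare \cite{LR}.

\begin{proposition}[Lifting]\label{lift}
Let $u$ be a $0$-solution in $\R^n$ whose operators satisfy {\rm(H2)} and \eqref{block}. Define
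$$
W(x',s,t)=u(x',s)-u(x',t).
$$
Then $\widehat\M^+(D^2W^+)\ge0$ in $\R^{n+1}$.
\end{proposition}

\begin{proof}
At a point where $W^+=0$, any test function from above has nonnegative Hessian. So let $\varphi$ touch $W$ strictly from above at a point $z_0=(x_0',s_0,t_0)$ with $W(z_0)>0$. The functions
$$
u(x)-u(y)-\varphi(x',x_n,y_n)-j|x'-y'|^2
$$
have local maxima at points $(x^j,y^j)$ with $x^j\to(x_0',s_0)$ and $y^j\to(x_0',t_0)$ as $j\to\infty$. In particular $u(x^j)>u(y^j)$ for large $j$. Let $X,Y$ be given by (T4), with $\tau=1/(2j)$, and let $N$ be the matrix of the quadratic form
$$
N[\xi,s,t]=X[\xi,s]-Y[\xi,t].
$$
The penalization has no effect on pairs of vectors $(\xi,s)$, $(\xi,t)$ with the same $\xi$. Therefore
\begin{equation}\label{Nbound}
N\le D^2\varphi(z_0)+o(1)I\qquad\text{as }j\to\infty .
\end{equation}

We claim that there are matrices $P,Q$ as in Lemma \ref{glue} such that
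\begin{equation}\label{PQ}
\tr(PX)\ge\tr(QY).
\end{equation}
If $u(x^j)>0$, then $F_+(X)\ge0$, and by \eqref{minmax} one of $F_\pm(Y)$ is nonpositive. If $u(x^j)\le0$, then $u(y^j)<0$, so $F_-(Y)\le0$, and by \eqref{minmax} one of $F_\pm(X)$ is nonnegative. This leaves two possibilities.
\begin{itemize}
\item $F(X)\ge0\ge F(Y)$ for the same operator $F\in\{F_+,F_-\}$. Then $\M^+(X-Y)\ge0$, and we take for $P=Q$ a matrix in $\A$ that realizes $\M^+(X-Y)$.
\item $F_+(X)\ge0\ge F_-(Y)$. Then (H2) gives $\tr(A_+X)\ge0\ge\tr(\mu A_-Y)$, and we take $P=A_+$ and $Q=\mu A_-$.
\end{itemize}
This proves the claim.

Let $E$ be the matrix given by Lemma \ref{glue}. The form $N$ has no $st$ term, and its two summands involve only the variables $(\xi,s)$ and $(\xi,t)$, respectively. Hence
$$
\widehat\M^+(N)\ge\tr(EN)=\tr(PX)-\tr(QY)\ge0 .
$$
By \eqref{Nbound}, $\widehat\M^+(D^2\varphi(z_0))\ge0$.
\end{proof}

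\section{Global solutions}\label{sec:global}

We combine the lifting with the half-space barriers to classify the possible blow-ups.

\begin{theorem}[Liouville theorem]\label{liouville}
Let $u$ be a $0$-solution in $\R^n$ whose operators satisfy {\rm(H2)} and {\rm(H3)}. If $|u(x)|\le C(1+|x|)$, then $u$ is affine.
\end{theorem}

\begin{proof}
We use induction on $n$, starting from $n=1$, where every function in $\cS$ is affine. If $u$ has no zeros, it solves a single equation and (T1) applies. So we may assume that $u(0)=0$ and that \eqref{block} holds. Let $W$ be as in Proposition \ref{lift}.

Suppose first that $W\equiv0$. Then $u=u(x')$ is a $0$-solution in $\R^{n-1}$ for the operators $X'\mapsto F_\pm(\diag(X',0))$. These satisfy (H2) with the upper left blocks of $A_\pm$, which are proportional. Hence $u$ is affine by induction.

Now suppose that $W\not\equiv0$. Since $W$ changes sign when $s$ and $t$ are exchanged, it is positive somewhere. After reflecting $x_n$ if necessary, it is positive at a point of the half-space $H=\{s>t\}$. Set
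$$
L=\sup_H\frac{W^+}{s-t}>0 .
$$
The function $W^+$ is a subsolution, it vanishes on $\partial H$, and it is at most $CR$ in $B_R$ for $R\ge1$. Applying (T3)(a) in $B_R$ and letting $R\to\infty$, we find that $L<\infty$. Consequently
$$
Z:=L(s-t)-W^+\quad\text{satisfies}\quad Z\ge0,\quad\widehat\M^-(D^2Z)\le0\quad\text{in }H .
$$

By Lemma \ref{compact} there are $R_k\to\infty$ such that $u^k(x):=u(R_kx)/R_k$ converges locally uniformly to a $0$-solution $U$, for some limiting operators $\widetilde F_\pm$. Then $Z_k(z):=Z(R_kz)/R_k$ converges to
$$
Z_\infty=L(s-t)-\big(U(x',s)-U(x',t)\big)^+ .
$$
We claim that $Z_\infty\equiv0$ in $H$. If not, the functions $Z_k$ have a common positive lower bound on a fixed ball of $H$, for large $k$. By (T3)(b), $Z_k\ge c(s-t)$ in $H\cap B_1$, with $c>0$ independent of $k$. Scaling back, $Z\ge c(s-t)$ in $H\cap B_{R_k}$ for all large $k$, and hence in $H$. This contradicts the definition of $L$.

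The claim says that $U(x+\tau e_n)=U(x)+L\tau$ for all $x$ and $\tau$. Since $L>0$, every point has a vertical translate in $\{U>0\}$. Thus $\widetilde F_+(D^2U)=0$ in all of $\R^n$. By (T1), $U(x)=q\cdot x$, and $q\ne0$ because $q_n=L$.

For large $k$, Proposition \ref{flat} applies to the $0$-solution $u^k/|q|$. Scaling back, we obtain vectors $p_k$ with $|p_k|\le2|q|$ and
$$
|u(x)-p_k\cdot x|\le|q|\,R_k^{-\gamma}|x|^{1+\gamma}\quad\text{in }B_{R_k}.
$$
Letting $k\to\infty$ shows that $u$ is linear.
\end{proof}

\section{Lipschitz estimates}\label{sec:lip}

We can now state and prove the main result.

\begin{theorem}[Lipschitz regularity]\label{main}
Let $u$ be a bounded solution of \eqref{P} in $B_1\subset\R^n$. Assume {\rm(H1)}, {\rm(H2)} and {\rm(H4)}. If $n\ge4$, assume also {\rm(H3)}. Then
$$
\|\nabla u\|_{L^\infty(B_{1/2})}\le C\big(1+\|u\|_{L^\infty(B_1)}+\|f\|_\infty\big),
$$
where $C$ is universal.
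\end{theorem}

\begin{proof}
By Lemma \ref{sections}, (H3) holds in every case. Let $N=1+\|u\|_{L^\infty(B_1)}+\|f\|_\infty$. For a zero $x_0\in B_{3/4}$ of $u$, define
$$
m(r)=\frac1r\sup_{B_r(x_0)}|u_{\kappa(x_0)}|,\qquad 0<r\le\frac18 .
$$
We claim that
\begin{equation}\label{growth}
m(r)\le CN\qquad\text{for all }0<r\le\tfrac18 .
\end{equation}

If not, then for each integer $k>8K$ there are a solution $u_k$ and a zero $x_k$ for which $\sup m_k>4kN_k$. The function $m_k$ is continuous and $m_k(1/8)\le8KN_k$. So there is a largest radius $r_k$ with $m_k(r_k)=kN_k$, and $r_k\le K/k$. Let $v_k$ be the rescaling \eqref{scaling} of $u_k$ at $x_k$, with $r=r_k$ and $M=kN_k$. Then
$$
v_k(0)=0,\qquad\sup_{B_1}|v_k|=1,\qquad\sup_{B_R}|v_k|\le R\quad\text{for }1\le R\le\frac1{8r_k}.
$$
By \eqref{small}, for each fixed $R$ the function $v_k$ is a $\delta_k$-solution in $B_R$ with $\delta_k\to0$. By Lemma \ref{compact}, a subsequence converges locally uniformly to a $0$-solution in $\R^n$ with linear growth, whose operators satisfy (H2) and (H3). By Theorem \ref{liouville} and the normalization, the limit is $e\cdot x$ for a unit vector $e$.

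For large $k$, Proposition \ref{flat} now gives $|v_k(x)|\le4|x|$ in $B_1$. This means that $m_k(r)\le4kN_k$ for $r\le r_k$. For $r\ge r_k$ we have $m_k(r)\le kN_k$, by the choice of $r_k$. This contradicts $\sup m_k>4kN_k$ and proves \eqref{growth}.

Finally, let $x\in B_{1/2}$ with $u(x)\ne0$, and let $d=\min\{\dist(x,\{u=0\}),1/16\}$. Then $|u|\le CNd$ in $B_d(x)$. This follows from \eqref{growth} at a nearest zero if $d<1/16$, and is trivial otherwise. The interior estimate (T1) in $B_d(x)$ gives $|\nabla u(x)|\le CN$. Since $u$ is continuous, this bound on $\{u\ne0\}$ implies that $u$ is $CN$-Lipschitz in $B_{1/2}$.
\end{proof}

\section{Differentiability and composite media}\label{sec:diff}

When the law imposes no jump on the gradient, the same argument gives more than a Lipschitz bound. By \eqref{corner}, the free boundary condition in the next theorem holds whenever $\M^-(D^2u)\le C$ and $\M^+(D^2u)\ge-C$ in $B_1$ for some constant $C$. The law $u_\nu^+=\kappa u_\nu^-$, with $\kappa>0$ constant, reduces to this case by passing to $u_\kappa$.

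\begin{theorem}\label{diff}
Assume {\rm(H1)} and {\rm(H2)}, and also {\rm(H3)} if $n\ge4$. Let $u$ be a bounded solution of \eqref{P} in $B_1$ with $g\equiv1$, the free boundary condition being imposed for all $p\ne0$. Then
$$
\|u\|_{C^{1,\beta}(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+\|f\|_\infty\big)
$$
for universal $\beta\in(0,1)$ and $C$. In particular, $\{u=0\}$ is a $C^{1,\beta}$ hypersurface near each of its points where $\nabla u\ne0$.
\end{theorem}

\begin{proof}
After dividing $u$ by a constant, we may assume $\|u\|_\infty+\|f\|_\infty\le1$. We claim that there is a universal integer $k$ such that, at every zero $x_0\in B_{3/4}$, some vector $q$ satisfies
\begin{equation}\label{pointwise}
|q|\le3k,\qquad |u(x_0+y)-q\cdot y|\le3k\,|y|^{1+1/k}\quad\text{for }|y|<\tfrac18 .
\end{equation}
Suppose that for each $k>64$ this fails for some $u_k$ and $x_k$. Since it fails with $q=0$, there is a largest $r_k<1/8$ such that $\sup_{B_{r_k}(x_k)}|u_k|=k\,r_k^{1+1/k}$, and $r_k\le k^{-1/2}$. The functions
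$$
v_k(x)=\frac{u_k(x_k+r_kx)}{k\,r_k^{1+1/k}}
$$
satisfy $v_k(0)=0$, $\sup_{B_1}|v_k|=1$, and $\sup_{B_R}|v_k|\le R^{1+1/k}$ for $1\le R\le1/(8r_k)$. Their sources are at most $1/k$ and their ratio is $1$. So they are $\delta_k$-solutions on each fixed ball, with $\delta_k\to0$. As in Theorem \ref{main}, a subsequence converges to $e\cdot x$ with $|e|=1$. Proposition \ref{flat} gives $p_k$ with $|p_k|\le2$ and $|v_k-p_k\cdot x|\le|x|^{1+\gamma}$ in $B_1$. Together with the growth bound outside $B_1$, this yields
$$
|v_k-p_k\cdot x|\le3|x|^{1+1/k}\quad\text{in }B_{1/(8r_k)}
$$
for large $k$. Scaling back gives \eqref{pointwise} with $q=k\,r_k^{1/k}p_k$, a contradiction.

Let $\beta=\min\{1/k,\gamma_0\}$. Take $x\in B_{1/2}$ with $0<d:=\dist(x,\{u=0\})<1/32$, and let $\ell_0$ be the affine function given by \eqref{pointwise} at a nearest zero. In $B_d(x)$, the function $u-\ell_0$ solves the same equation as $u$ and is bounded by $Cd^{1+\beta}$. By (T1) there is an affine function $\ell$ with $|\ell(x)|+d|\nabla\ell|\le Cd^{1+\beta}$ and
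$$
|u(y)-\ell_0(y)-\ell(y)|\le C|y-x|^{1+\beta}
$$
for $|y-x|\le d/2$. For larger $|y-x|$ the same bound follows from \eqref{pointwise} and the boundedness of $u$. Points with $d\ge1/32$ are covered directly by (T1). Thus $u$ has uniform pointwise $C^{1,\beta}$ expansions throughout $B_{1/2}$, which proves the estimate.
\end{proof}

For linear operators, the two materials need not be arranged according to the sign of $u$.

\begin{theorem}[Composites of two materials]\label{composite}
Let $A_\pm\colon B_1\to\A$ be continuous with modulus $\omega$. Assume that $n\le3$, or that {\rm(H3)} holds at each point. Let $u$ be bounded and continuous and satisfy, in the viscosity sense,
\begin{equation}\label{two}
\min_\pm\tr(A_\pm(x)D^2u)\le f_0,\qquad\max_\pm\tr(A_\pm(x)D^2u)\ge-f_0\qquad\text{in }B_1
\end{equation}
for a constant $f_0\ge0$. Then
$$
\|u\|_{C^{1,\beta}(B_{1/2})}\le C\big(\|u\|_{L^\infty(B_1)}+f_0\big),
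$$
where $\beta=\beta(n,\lambda,\Lambda)\in(0,1)$ and $C$ is universal.
\end{theorem}

By Bony's maximum principle \cite{L}, the theorem applies to every bounded $W^{2,n}_{\rm loc}$ solution of
$$
\tr\big((A_+\chi_D+A_-\chi_{B_1\setminus D})D^2u\big)=f,\qquad|f|\le f_0,
$$
where $D$ is any measurable set. The estimate does not depend on $D$.

\begin{proof}
Let $\hat\gamma$ be the exponent in (T3)(c) for the operators $\widehat\M^\pm$ in $\R^{n+1}$, and put $\beta=\hat\gamma/2$.

We first show that an entire solution of \eqref{two}, with constant matrices, $f_0=0$ and $|u|\le C(1+|x|)^{1+\beta}$, is affine. Choose coordinates so that \eqref{block} holds. In the proof of Proposition \ref{lift}, inequality \eqref{PQ} now holds with $P,Q\in\{A_+,\mu A_-\}$, whatever the signs of $u$ and $W$. Hence $\widehat\M^+(D^2W)\ge0$ in $\R^{n+1}$. Exchanging $s$ and $t$ gives $\widehat\M^-(D^2W)\le0$ as well. Since $W=0$ on $\{s=t\}$, (T3)(c) yields, for $R\ge1$,
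$$
|W(z)-a(s-t)|\le CR^{\beta-\hat\gamma}|z|^{1+\hat\gamma}\quad\text{in }B_R\cap\{s>t\}.
$$
Here $a$ is determined by the normal derivative of $W$ at the origin, so it does not depend on $R$. Letting $R\to\infty$, we obtain $u(x)=ax_n+\phi(x')$. By \eqref{block} and \eqref{two}, $\phi$ solves a linear elliptic equation with constant coefficients. As its growth is subquadratic, $\phi$ is affine.

In the general case, normalize so that $\|u\|_\infty+f_0\le1$. By Campanato's characterization of $C^{1,\beta}$, it suffices to bound
$$
E(r)=r^{-1-\beta}\min_{\ell\text{ affine}}\|u-\ell\|_{L^\infty(B_r(x_0))},\qquad x_0\in B_{3/4},\quad 0<r\le\tfrac18 .
$$
Suppose there is no universal bound. For each $k>64$ we find $u_k$, $x_k$ and a largest radius $r_k$ with $E_k(r_k)=k$, and necessarily $r_k\to0$. Let $\ell_k$ be optimal at that radius, and set
$$
v_k(x)=\frac{(u_k-\ell_k)(x_k+r_kx)}{k\,r_k^{1+\beta}} .
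$$
Then $\|v_k\|_{L^\infty(B_1)}=1$, and the distance from $v_k$ to the affine functions in $L^\infty(B_1)$ equals $1$. In $L^\infty(B_R)$, for $1\le R\le1/(8r_k)$, this distance is at most $R^{1+\beta}$. Comparing the optimal affine functions at consecutive dyadic radii gives $|v_k|\le CR^{1+\beta}$ in $B_R$. By (T1) and stability, a subsequence converges locally uniformly to an entire solution of the kind just considered. This limit is not affine, which is a contradiction.
\end{proof}

\section{Failure in dimension four}\label{sec:four}

We conclude by showing that three is the largest dimension in which (H3) can be omitted. Segregated homogeneous pairs of degree less than one appear in \cite{CDS,ST}. In the example below, a symmetry makes the two slopes agree.

\begin{proposition}\label{four}
For each $\alpha\in(0,1)$ there are constant positive definite $4\times4$ matrices $A_\pm$ and a nonzero continuous function $u$ on $\R^4$, homogeneous of degree $\alpha$, with the following properties. It solves \eqref{P} with $F_\pm(X)=\tr(A_\pm X)$, $f_\pm=0$ and $g\equiv1$, and it satisfies \eqref{two} with $f_0=0$.
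\end{proposition}

\begin{proof}
Write $x=(y,z)\in\R^2\times\R^2$. A function $H=|x|^\alpha\phi(\varsigma)$, with $\varsigma=|z|^2/|x|^2$, is harmonic in $\{y\ne0\}$ if $\phi$ is smooth on $[0,1)$ and
$$
\varsigma(1-\varsigma)\phi''+(1-2\varsigma)\phi'+\frac{\alpha(\alpha+2)}{4}\phi=0 .
$$
Take the hypergeometric solution
$$
\phi(\varsigma)=\sum_{j\ge0}\frac{(-\alpha/2)_j\,(1+\alpha/2)_j}{(j!)^2}\,\varsigma^j .
$$
Its coefficients with $j\ge1$ are negative and comparable to $-1/j$. So $\phi$ decreases from $1$ to $-\infty$ on $[0,1)$, and it has a single, simple zero. Therefore $H>0$ precisely when $|z|<\tau|y|$, for some $\tau>0$. Define
$$
u(y,z)=\begin{cases}H(y,\tau z)&\text{if }|z|\le|y|,\\-H(z,\tau y)&\text{if }|y|\le|z|.\end{cases}
$$
Then
$$
\Delta_yu+\tau^{-2}\Delta_zu=0\ \text{ in }\{u>0\},\qquad\tau^{-2}\Delta_yu+\Delta_zu=0\ \text{ in }\{u<0\}.
$$
The function $u$ depends only on $(|y|,|z|)$ and is odd under the exchange of these two variables. Its two normal derivatives on the cone $\{|y|=|z|\}$ thus coincide, and $u$ is locally $C^{1,1}$ away from the origin. There \eqref{two} follows from Bony's maximum principle, and the free boundary condition follows from \eqref{corner}. On the two coordinate planes, $u$ equals $|y|^\alpha$ and $-|z|^\alpha$. So no $C^2$ function touches any $u_a$ at the origin, and there is nothing to check at that point.
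\end{proof}

Adding variables on which $u$ does not depend gives examples in every dimension $n\ge4$. Hence the Lipschitz estimate for \eqref{P}, under (H1) and (H4), holds for all pairs of linear operators exactly when $n\le3$.

\end{document}
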